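\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.4cm,right=2.4cm,bottom=2.8cm,top=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\euc}{\omega_{euc}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\inj}{inj}

\begin{document}

\title[K\"ahler surfaces with scalar curvature bounded below]{Geometric estimates for K\"ahler surfaces with scalar curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
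We prove that a K\"ahler surface with scalar curvature bounded below and almost Euclidean entropy is close to $\C^2$ in the measured Gromov--Hausdorff sense at every point and every small scale, through bi-H\"older holomorphic charts. No assumption on the Ricci curvature is made. The analogous statement is known to fail for Riemannian four-manifolds, and we show that it fails for K\"ahler manifolds of every higher dimension. The proof rests on an almost monotonicity property of the K\"ahler--Ricci flow.
\end{abstract}

\maketitle

\section{Introduction}

A lower bound on the Ricci curvature is the usual link between estimates for a complex Monge--Amp\`ere equation and the metric geometry of its solution. Let $(X,\theta)$ be a K\"ahler manifold of complex dimension $n$, and let $\omega=\theta+\ddbar\varphi$ be a K\"ahler form with
\begin{equation}\label{cma}
(\theta+\ddbar\varphi)^n=e^F\theta^n .
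\end{equation}
Suppose that $X$ is compact, that $e^F$ is bounded in $L^p$ for some $p>1$, and that $\Ric(\omega)\geq-A\theta$. Fu, Guo and Song \cite{FGS} proved that the diameter of $\omega$ is then bounded, and that
\begin{equation}\label{fgs}
\omega\geq C^{-1}\theta,\qquad C^{-1}r^{2n}\leq \vol B(x,r)\leq Cr^{2n}\quad (0<r<1).
\end{equation}
This brings the solutions within reach of Cheeger--Colding theory. That theory starts from an $\epsilon$-regularity theorem \cite{Co,CC}: a ball with almost nonnegative Ricci curvature and almost Euclidean volume is Gromov--Hausdorff close to a Euclidean ball, and so are all smaller balls well inside it. In the K\"ahler case such a ball carries holomorphic coordinates, by the work of Liu and Sz\'ekelyhidi \cite{LS}.

One would like to know how much of this survives when only the scalar curvature is bounded below. Neither Yau's Schwarz lemma \cite{Y2} nor volume comparison is then available, and the volume of balls has to be replaced by Perelman's entropy \cite{P} as the measure of noncollapsing.

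\begin{defn}
Let $(X,g)$ be a Riemannian manifold of real dimension $2n$ with scalar curvature $R$. For $T>0$, the entropy $\nu(g,T)$ is the infimum of
$$\int_X\left(4t|\nabla u|^2+tRu^2-u^2\log u^2\right)dV-n\log(4\pi t)-2n$$
over $0<t<T$ and $u\in C_c^\infty(X)$ with $\int_Xu^2dV=1$.
\end{defn}

The entropy of Euclidean space is zero. Lee, Naber and Neumayer \cite{LNN} showed that in every real dimension at least four, the conditions $R\geq-\delta$ and $\nu(g,2)\geq-\delta$ do not control the distance function, however small $\delta$ is. The metric can be made very short along a curve, at almost no cost in scalar curvature or entropy. Such curves are now called drawstrings \cite{KX}. For this reason the $\epsilon$-regularity theorem of \cite{LNN} is stated for a weaker, Sobolev-type distance $d_p$. Gromov--Hausdorff closeness is recovered if one also assumes almost Euclidean upper bounds for the volumes of balls \cite{N}. For K\"ahler tori with almost nonnegative scalar curvature, a weak stability theorem was proved by Chu and Lee \cite{CL}.

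Our main result is that K\"ahler surfaces have no drawstrings in this setting, so that $\epsilon$-regularity holds for the Riemannian distance itself. We normalize so that $\euc=\ddbar|z|^2$ corresponds to the Euclidean metric, and write $\B_r\subset\C^n$ for the Euclidean ball of radius $r$. We put $S(\omega)=\tr_\omega\Ric(\omega)$, so that $R=4S$.

\begin{theorem}\label{main1}
For every $\epsilon\in(0,1/2)$ there exists $\delta>0$ with the following property. Let $(X,g)$ be a complete K\"ahler surface with bounded curvature and K\"ahler form $\omega$, and suppose that
\begin{equation}\label{hyp}
R\geq-1,\qquad \nu(g,2)\geq-\delta .
\end{equation}
Then the following hold for all $x\in X$ and $r\in(0,1]$.
\begin{enumerate}
\item The Gromov--Hausdorff distance between $B(x,r)$ and $\B_r$ is at most $\epsilon r$. Moreover, there is an injective holomorphic map $z:B(x,r)\to\C^2$ with $z(x)=0$, whose image contains $\B_{(1-\epsilon)r}$, such that $\omega\geq(1-\epsilon)z^*\euc$ and, for $y,y'\in B(x,r)$,
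$$(1-\epsilon)|z(y)-z(y')|\leq d(y,y')\leq 2r^{\epsilon}|z(y)-z(y')|^{1-\epsilon}.$$
\item $(1-\epsilon)\vol\B_r\leq\vol B(x,r)\leq(1+\epsilon)\vol\B_r$.
\smallskip
\item There is an absolute constant $C$ such that for all $v\in C^\infty(X)$,
$$\inf_{c\in\mathbb R}\int_{B(x,r)}|v-c|^2dV\leq Cr^2\int_{B(x,5r)}|\nabla v|^2dV .$$
\end{enumerate}
\end{theorem}

The bound on the curvature is only qualitative. It enters none of the constants, and it is automatic when $X$ is compact. Neither the complex structure nor the K\"ahler class is fixed.

Parts (1) and (2) are almost sharp forms of the two estimates in \eqref{fgs}. Part (1) gives the gradient estimate $|df|(x)\leq(1+C\epsilon)r^{-1}\sup_{B(x,r)}|f|$ for holomorphic functions. Parts (2) and (3) give the parabolic Harnack inequality and two-sided Gaussian bounds for the heat kernel at small scales \cite{SC}.

The smallness of the entropy cannot be relaxed to an arbitrary lower bound. The scalar-flat product of $\mathbb{CP}^1$ and the hyperbolic plane has bounded geometry and a spectral gap, so it satisfies a Euclidean Sobolev inequality. All its rescalings therefore have entropy bounded below, while its volume growth is exponential.

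The analytic core of the paper is a second order estimate for equation \eqref{cma}.

\begin{defn}
A K\"ahler form $\theta$ on $X$ is $\eta$-flat if for every $p\in X$ there is a biholomorphism $z_p$ from a neighborhood $O_p$ of $p$ onto $\B_5$, with $z_p(p)=0$, such that $\|\theta-\euc\|_{C^2(\B_5)}\leq\eta$ in these coordinates.
\end{defn}

\begin{prop}\label{main2}
For every $n$ and $\epsilon>0$ there exists $\eta>0$ with the following property. Let $\theta$ be $\eta$-flat, and let $\omega=\theta+\ddbar\varphi$ be a K\"ahler form satisfying \eqref{cma} and
$$|\varphi|+|d\varphi|_\theta\leq\eta,\qquad S(\omega)\geq-1 .$$
Assume also, with arbitrary constants, that $\omega$ is uniformly equivalent to $\theta$ and that $\varphi$ is uniformly bounded in $C^3$ in the charts $z_p$. Then
$$\omega\leq(1+\epsilon)e^F\theta,\qquad\text{or equivalently}\qquad\theta^{n-1}\leq(1+\epsilon)\omega^{n-1}.$$
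\end{prop}

Yau's second order estimate \cite{Y1} uses a lower bound for $\Delta_\theta F$. The estimates of Chen and Cheng \cite{ChCh} control the scalar curvature from both sides, and the recent interior estimate of Hung, Liu and Trudinger \cite{HLT} uses a modulus of continuity for $F$. In Proposition \ref{main2} there is no uniform upper bound on $F$.

The proposition is applied along the K\"ahler--Ricci flow. Under a lower bound on the Ricci curvature, the flow cannot expand the metric much. The next theorem says that a lower bound on the scalar curvature has the same effect on $\omega^{n-1}$.

\begin{theorem}\label{main3}
For every $n\geq2$ and $\epsilon>0$ there exists $\lambda>0$ with the following property. Let $\omega(t)$, $t\in[0,1]$, be a complete solution of $\partial_t\omega=-\Ric(\omega)$ with bounded curvature on a complex $n$-fold. Suppose that
\begin{equation}\label{flow}
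S(\omega(0))\geq-1,\qquad|Rm(\omega(t))|\leq\frac{\lambda}{t},\qquad\inj(\omega(t))\geq\sqrt{\frac t\lambda}\qquad(0<t\leq1).
\end{equation}
Then
$$\omega(t)^{n-1}\leq(1+\epsilon)\,\omega(s)^{n-1}\qquad\text{for all }0\leq s\leq t\leq1 .$$
\end{theorem}

The curvature bound in \eqref{flow} by itself gives only the factor $(t/s)^{C\lambda}$, which blows up as $s\to0$. When $n=2$, Theorem \ref{main3} is an inequality between the metrics themselves, and this is where the dimension enters. It also yields a structure theorem for limits.

\begin{theorem}\label{main4}
For every $\epsilon\in(0,1/2)$ there exists $\delta>0$ such that every sequence $(X_j,g_j,x_j)$ of complete K\"ahler surfaces with bounded curvature satisfying \eqref{hyp} has a subsequence converging in the pointed measured Gromov--Hausdorff sense to a space $(Z,d,m,x)$ with the following properties.
\begin{enumerate}
\item $Z$ is a smooth complex surface. The distance $d$ is locally bi-H\"older equivalent to a smooth distance, and $(Z,d)$ has Hausdorff dimension four.
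\item The forms $\omega_j$ converge weakly to a K\"ahler current $\omega_\infty$ on $Z$ with Lipschitz local potentials, and $m=\omega_\infty^2/8$.
\item Parts (1) and (2) of Theorem \ref{main1} hold on $Z$.
\end{enumerate}
\end{theorem}

Our last result shows that the restriction to surfaces is necessary.

\begin{theorem}\label{main5}
For every $n\geq3$ and $\delta>0$ there is a complete K\"ahler metric $g$ on $\C^n$ with bounded curvature such that $R\geq-\delta$ and $\nu(g,2)\geq-\delta$, but some ball of radius one has volume larger than $\delta^{-1}$.
\end{theorem}

The dichotomy is suggested by the linearized problem. At the flat metric, the condition $S\geq0$ linearizes to $-\Delta^2\varphi\geq0$. The fundamental solution of $-\Delta^2$ is a positive multiple of $\log|z|$ on $\C^2$, which is plurisubharmonic. On $\C^n$ with $n\geq3$ it is a positive multiple of $-|z|^{4-2n}$, which is not.

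Proposition \ref{main2} is proved by a maximum principle on a space of holomorphic annuli. The idea of maximizing a functional of holomorphic curves, and summing its second variations over a frame that is unitary on the boundary, comes from the recent proof of Kobayashi's canonical ampleness conjecture \cite{O}; see also \cite{I}. The way we obtain boundary regularity of the maximizer follows that line of work as well (cf.\ \cite{QT}). Our functional compares the symplectic area enclosed by a loop with the conformal modulus of an annulus attached to it and with the mean of $F$ along it. It requires a frame of positive winding number that does not disturb the outer end of the annulus, and we construct this frame from Nehari's theorem.

\section{Proof of Proposition \ref{main2}}

Throughout this section $\epsilon\in(0,1/4)$ and $\Lambda=1+\epsilon$. We write $C$ for constants depending only on $n$, and $C_\epsilon$ for constants depending on $n$ and $\epsilon$. Constants $C_\omega$ may also depend on $\omega$ and $\varphi$. It is enough to prove that $\omega\leq(1+C\epsilon)e^F\theta$.

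Fix a smooth function $\chi:\C^n\to[0,7]$ which vanishes on $\B_1$ and equals $7$ outside $\B_2$. Fix $K=K(n)$ so large that, for small $\eta$, the form
$$\beta=K\theta-\Ric(\theta)$$
satisfies $\beta\geq(1+\sup|\ddbar\chi|)\,\euc$ in every chart. We will choose small constants $\rho$, $r_0$ and $\eta$, in this order, depending only on $n$ and $\epsilon$. In particular $\rho^2\leq\epsilon$ and $\eta\leq\rho^2\log\Lambda$. By the local $\partial\bar\partial$-lemma, in each chart
\begin{equation}\label{pot}
\omega=\ddbar(|z|^2+\psi)\quad\text{on }\B_4,\qquad\|\psi\|_{C^1}\leq C\eta,\qquad\|\psi\|_{C^2}\leq C_\omega .
\end{equation}
Likewise $\theta$ and $\beta$ have potentials on $\B_4$ within $C\eta$ of $|z|^2$ and $K|z|^2$.

\begin{lemma}\label{Flow}
We have $F\geq-C\sqrt\eta$.
\end{lemma}

\begin{proof}
The bounded function $F+\eta^{-1/2}\varphi$ satisfies
$$\Delta_\omega(F+\eta^{-1/2}\varphi)=-S(\omega)+\tr_\omega\Ric(\theta)+\eta^{-1/2}(n-\tr_\omega\theta).$$
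By the Omori--Yau principle, it has a minimizing sequence along which $\tr_\omega\theta\leq n+C\sqrt\eta$. Along this sequence $F\geq-C\sqrt\eta$, by the inequality of arithmetic and geometric means. The lemma follows because $\eta^{-1/2}|\varphi|\leq\sqrt\eta$.
\end{proof}

\begin{defn}
An annulus at $p\in X$ is a pair $(f,r)$, where $0<r\leq1/8$ and $f:\{r<|\zeta|<1\}\to X$ is holomorphic, such that $f$ maps $\{1/4<|\zeta|<1\}$ into $O_p$ and has there a Laurent decomposition
$$z_p\circ f=a+h+k$$
of the following kind. The constant $a$ satisfies $|a|\leq3$. The map $h$ is holomorphic on $\{|\zeta|<1\}$, with $h(0)=0$ and $|h|\leq\rho$. The map $k$ is holomorphic on $\{|\zeta|>1/4\}\cup\{\infty\}$, with $k(\infty)=0$ and $|k|\leq\rho$.
\end{defn}

For a closed real $(1,1)$-form $\alpha$, let $A_\alpha(1/2)$ be the integral of $\alpha/2\pi$ over a disc in $O_p$ bounded by the loop $f|_{|\zeta|=1/2}$. Define $A_\alpha(s)$ for all $s\in(r,1)$ by
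$$A_\alpha(s')-A_\alpha(s)=\frac1{2\pi}\int_{s<|\zeta|<s'}f^*\alpha .$$
This function is nondecreasing if $\alpha\geq0$. We call the annulus \emph{admissible} if
$$A_\omega(r):=\lim_{s\downarrow r}A_\omega(s)>0 .$$
The loop $f|_{|\zeta|=1/2}$ has length at most $C\rho$. Therefore
\begin{equation}\label{half}
A_\theta(1/2)\leq C\rho^2,\qquad A_\beta(1/2)\leq C\rho^2,\qquad A_\omega(1/2)\leq C_\omega .
\end{equation}
Let $M_s$ denote the mean over $|\zeta|=s$. By Stokes' formula,
\begin{equation}\label{stokes}
\frac{d}{d\log s^2}M_s(v\circ f)=A_{\ddbar v}(s).
\end{equation}
This holds for functions $v$ on $X$. It also holds for functions on $\B_4$, as long as the part of the annulus between the radii $s$ and $1/2$ is mapped into $\B_4$.

\begin{lemma}\label{apriori}
Every admissible annulus at $p$ has the following properties.
\begin{enumerate}
\item $f$ maps $\{\Lambda r\leq|\zeta|<1\}$ into $\{|z_p-a|\leq1/4\}$, and on this set $|h|\leq\rho|\zeta|$ and $|k|\leq r/|\zeta|$.
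\item $A_\omega(r)\leq\Lambda^4\rho^2r^2+C_\epsilon\eta$ and $A_\omega(r)\leq C_\epsilon\sqrt r$.
\item $A_\omega(r)\leq C_\omega r^2$.
\item $\int_r^{1/2}A_\alpha(s)\,d\log s^2\leq C\rho^2$ for $\alpha=\theta$ and for $\alpha=\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Integrate \eqref{stokes} with $v=\varphi$ from $r$ to $\sqrt\Lambda r$. Since $A_\omega>0$, we get $A_\theta(\sqrt\Lambda r)\geq-2\eta/\log\Lambda$. By \eqref{half}, the $\theta$-area of $f$ on $\{\sqrt\Lambda r<|\zeta|<1/2\}$ is at most $C\rho^2$. Hence for some $s\in(\sqrt\Lambda r,\Lambda r)$ the loop $f|_{|\zeta|=s}$ has $\theta$-length at most $C_\epsilon\rho$.

By Lelong's lower bound for the area of a holomorphic curve, every point of $f(\{s\leq|\zeta|\leq1/2\})$ is within distance $C\rho$ of one of the two boundary loops. This set is connected, so its diameter is at most $C_\epsilon\rho$. For small $\rho$ this proves the first assertion. In particular $k$ extends to $|\zeta|\geq\Lambda r$ with $|k|\leq1/2$, and the bounds on $h$ and $k$ follow from the Schwarz lemma.

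(2) Write $h=\sum_{j\geq1}h_j\zeta^j$. The negative modes contribute negatively to $A_{\euc}$, so for $\Lambda r\leq s\leq1/2$ we have $A_{\euc}(s)\leq\sum j|h_j|^2s^{2j}\leq\rho^2s^2$. Suppose that $\Lambda r\leq s$ and $\Lambda s\leq1/2$. Averaging $A_\omega$ over $[s,\Lambda s]$ gives
$$A_\omega(r)\leq\Lambda^2\rho^2s^2+\frac{M_{\Lambda s}(\psi\circ f)-M_s(\psi\circ f)}{\log\Lambda^2}.$$
The choice $s=\Lambda r$ gives the first bound. For $s=\sqrt r$, both circles are mapped within distance $C\sqrt r$ of $a$, and this gives the second.

(3) Let $\Phi=|z|^2+\psi$ and $m^2=M_{\Lambda r}|k|^2$. We have
$$\Phi(a+h+k)=\Phi(a+k)+d\Phi_a(h)+O\big(C_\omega|h|(|h|+|k|)\big),$$
and the circle means of $d\Phi_a(h)$ vanish. For some $c_\omega>0$, the function $\Phi(a+k)-c_\omega|k|^2$ is subharmonic on $\{|\zeta|\geq\Lambda r\}\cup\{\infty\}$, so its circle means are nonincreasing. Also $M_{\Lambda^2r}|k|^2\leq\Lambda^{-2}m^2$. Therefore
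$$A_\omega(r)\log\Lambda^2\leq M_{\Lambda^2r}(\Phi\circ f)-M_{\Lambda r}(\Phi\circ f)\leq C_\omega(r^2+rm)-c_\omega(1-\Lambda^{-2})m^2\leq C_\omega r^2 .$$

(4) The integral over $[r,\Lambda r]$ is at most $C\rho^2$, by \eqref{half} and monotonicity. On $[\Lambda r,1/2]$ use \eqref{stokes} with the local potential of $\alpha$, together with $M_{1/2}|z_p\circ f|^2-M_{\Lambda r}|z_p\circ f|^2\leq\rho^2$.
\end{proof}

The function $G=F+K\varphi$ is bounded and Lipschitz. By the Cauchy--Schwarz inequality, for $r<s<s'\leq1/2$,
\begin{equation}\label{mod}
|M_{s'}(G\circ f)-M_s(G\circ f)|^2\leq C_\omega\log(s'/s)\,\big(A_\omega(s')-A_\omega(s)\big).
\end{equation}
So $M_r(G\circ f)$ is defined as a limit for every admissible annulus. Fix $\kappa\in(0,1)$ and define
\begin{equation}\label{functional}
\cF(f,r)=\log\frac{A_\omega(r)}{\rho^2r^2}-M_r(G\circ f)+\int_r^{1/2}A_\beta(s)\,d\log s^2-\chi(a)+\epsilon r^{1/4}+\kappa\log r^2 .
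\end{equation}
By Lemma \ref{apriori}, parts (3) and (4),
\begin{equation}\label{crude}
\cF\leq C_\omega+\kappa\log r^2 .
\end{equation}
By Lemma \ref{Flow} and Lemma \ref{apriori}, parts (2) and (4), there is $C_0=C_0(n)$ such that, once $\eta$ is small in terms of $\epsilon$, $\rho$ and $r_0$,
\begin{equation}\label{large}
\cF(f,r)\leq C_0\epsilon\qquad\text{whenever }r\geq r_0 .
\end{equation}
Our goal is to remove the condition $r\geq r_0$. Let $\cF^*$ be the supremum of $\cF$ over all $p$ and all admissible annuli at $p$. From now on we assume, for contradiction, that $\cF^*>C_0\epsilon$. Fix a point $p$ for which the supremum over the admissible annuli at $p$ exceeds both $C_0\epsilon$ and $\cF^*-1$.

\begin{lemma}\label{maximizer}
The supremum at $p$ is attained by an annulus $(f,r)$. It satisfies $r<r_0$, $|a|<2$, and $|k|\leq\rho/2$ on $\{|\zeta|>1/4\}$. The map $f$ extends continuously to $|\zeta|=r$, and $M_s|f'|^2_\theta$ is bounded along some sequence $s\downarrow r$.
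\end{lemma}

\begin{proof}
Let $(f_j,r_j)$ be a maximizing sequence. By \eqref{crude} we may assume that $r_j\to r>0$. The numbers $A_\omega(r_j)$ are then bounded away from zero. By \eqref{half}, the areas of $f_j$ on $\{r_j<|\zeta|<1/2\}$ are bounded. The metric $\theta$ has bounded geometry, and the outer parts of the annuli stay in a compact set. So by Gromov compactness and removal of singularities \cite[Chapter 4]{MS}, a subsequence converges, locally uniformly off a finite set, to a holomorphic map $f$ on $\{r<|\zeta|<1\}$.

The constraints on $a$, $h$ and $k$ pass to the limit. Area is lower semicontinuous, and $\omega$ and $\beta$ are positive. Hence $A_\omega(r)$ and the integral in \eqref{functional} are upper semicontinuous. The term $M_r(G\circ f)$ is continuous by \eqref{mod}. Thus $(f,r)$ is an admissible maximizer. By \eqref{large} we have $r<r_0$. By Lemma \ref{apriori}, $|k|\leq4r_0\leq\rho/2$ on $\{|\zeta|>1/4\}$.

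Suppose that $|a|\geq2$. Let $q=z_p^{-1}(a)$ and $\tilde f(\zeta)=f(\zeta/8)$. For small $r_0$, Lemma \ref{apriori} gives $|z_p\circ\tilde f-a|\leq\rho/3$ on $\{1/8\leq|\zeta|\leq2\}$. Both charts are almost isometric, so $|z_q\circ\tilde f|\leq\rho$ on this set. By Cauchy's estimates, $(\tilde f,8r)$ is an annulus at $q$ whose constant term lies in $\B_1$. Its functions $A_\alpha$ are those of $f$ evaluated at $s/8$, because the loop $\tilde f|_{|\zeta|=1/2}$ lies in a small ball common to both charts. So it is admissible, and
$$\cF(\tilde f,8r)\geq\cF(f,r)-\log64-C\rho^2+7\geq\cF(f,r)+1>\cF^* .$$
This is impossible, so $|a|<2$.

Finally, compare $(f,r)$ with its restriction $(f,re^{t/2})$ for small $t>0$. Put $D(t)=A_\omega(re^{t/2})-A_\omega(r)$. Maximality and \eqref{mod} give
$$\log\Big(1+\frac{D(t)}{A_\omega(r)}\Big)\leq Ct+C_\omega\sqrt{tD(t)} ,$$
so $D(t)=O(t)$. This gives the bound for $M_s|f'|_\theta^2$ along a sequence. By the mean value inequality for curves of small area \cite[Section 4.3]{MS}, it also gives $|f'(\zeta)|_\theta=O((|\zeta|-r)^{-1/2})$. Hence $f$ is H\"older continuous up to $|\zeta|=r$.
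\end{proof}

We next collect two facts from function theory. For a function $b$ on a circle centered at $0$ in the $w$-plane, let $b_+$ be the sum of its strictly positive Fourier modes. We call $b$ \emph{exterior} if $b_+=0$, that is, if $b$ extends holomorphically to the outside of the circle, including $\infty$. If $Y$ is bounded and exterior, then $(Yb)_+=(Yb_+)_+$.

The first fact is the Wiener--Masani factorization \cite{WM}. A smooth positive definite matrix function $\mathbf g$ on the unit circle equals $Y^*Y$, with $Y$ and $Y^{-1}$ smooth and exterior \cite[Theorem 8.1.1]{PS}. The same holds with the Sobolev space $H^1$ in place of $C^\infty$. Indeed, let a dot denote the angular derivative. In the smooth case $\dot YY^{-1}$ has only negative modes, and its sum with its adjoint is $(Y^*)^{-1}\dot{\mathbf g}Y^{-1}$. This bounds $Y$ in $H^1$ in terms of $\|\mathbf g\|_{H^1}$ and $\|\mathbf g^{-1}\|_\infty$, and the claim follows by approximation.

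The second fact is Nehari's theorem in its vector-valued form \cite{Ne,Pa}. For bounded $b:S^1\to\C^n$, the norm of the operator $\xi\mapsto(b\xi)_+$ on exterior scalar $L^2$ functions equals
$$\sigma(b)=\min\{\|\tilde b\|_\infty:\tilde b_+=b_+\}.$$

\begin{lemma}\label{nehari}
Let $b=b_+$ be a nonzero $\C^n$-valued trigonometric polynomial. There is a smooth map $U:S^1\to U(n)$ whose columns satisfy
$$(U_1)_+=b/\sigma(b),\qquad(U_2)_+=\dots=(U_n)_+=0,$$
and such that $\det U$ has winding number at least one.
\end{lemma}

\begin{proof}
We may assume that $\sigma(b)=1$. Put $x=1/w$. The operator $\xi\mapsto(b\xi)_+$ kills all high powers of $x$, so it attains its norm at a polynomial $\xi$ in $x$ with $\|\xi\|_2=1$. Let $y=(b\xi)_+$, and choose $U_1$ with $(U_1)_+=b$ and $|U_1|\leq1$. Then
$$1=\|y\|_2=\|(U_1\xi)_+\|_2\leq\|U_1\xi\|_2\leq1 .$$
Hence $U_1\xi=y$ and $|U_1|=1$. In particular $U_1$ is rational and bounded, so it is smooth on the circle.

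On the circle, $y^*$ is a row of polynomials in $x$ which vanish at $x=0$. Write $y^*=\gamma\ell$, where $\gamma$ is a scalar polynomial with $\gamma(0)=0$ and $\ell$ is a row of polynomials without common zeros. The kernel of $\ell$ is a trivial holomorphic bundle over the $x$-plane, and on the circle it equals $U_1^\perp$. By the Wiener--Masani factorization, it has a frame $U_2,\dots,U_n$ which is smooth on $|x|\leq1$, holomorphic inside, and orthonormal on the circle. The matrix $U=(U_1,\dots,U_n)$ is unitary and has the required positive part.

The linear form $v\mapsto\det(v,U_2,\dots,U_n)$ is $\ell$ times a continuous function without zeros on $|x|\leq1$. So $\det U$ and $\ell(U_1)$ have the same winding number. Now $\ell(U_1)\,\gamma\xi=|\xi|^2$. Away from finitely many points of the circle, therefore, $d\arg\ell(U_1)=-d\arg(\gamma\xi)$. As $w$ goes once around the circle, the integral of $-d\arg(x-x_0)$ is $2\pi$, $\pi$ or $0$, according as $|x_0|<1$, $|x_0|=1$ or $|x_0|>1$. Since $\gamma(0)=0$, the winding number is at least one.
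\end{proof}

We return to the maximizer and put $u(w)=f(rw)$ for $1\leq|w|<1/r$.

\begin{lemma}\label{variations}
There are a holomorphic frame $E$ of $u^*TX$ and a nonzero $b=b_+\in H^1(S^1,\C^n)$ with the following properties.
\begin{enumerate}
\item $E$ is continuous up to $|w|=1$ and is $\omega$-unitary there. For $|w|\geq4$, its matrix in the chart $z_p$ extends to an invertible holomorphic matrix on $\{|w|\geq4\}\cup\{\infty\}$.
\item Suppose that $U\in H^1(S^1,\C^n)$ and $c\in\C$ satisfy $U_+=cb$. Then there are admissible annuli $(f_\tau,|\mu_\tau|)$ at $p$, for $\tau$ near $0\in\C$, all with the same positive part $h$. The number $\mu_\tau$ and the map $u_\tau(w)=f_\tau(\mu_\tau w)$ depend holomorphically on $\tau$, and at $\tau=0$
$$\mu_0=r,\qquad u_0=u,\qquad\partial_\tau\mu_\tau=cr,\qquad\partial_\tau u_\tau=EU .$$
Here $U$ is extended by its Laurent series.
\end{enumerate}
\end{lemma}

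\begin{proof}
Let $\Omega=\{1\leq|w|\leq4\}$. Let $\cH$ be the Banach algebra of holomorphic functions on the interior of $\Omega$ with $H^1$ boundary values. It is a Hilbert space.

We use a theorem of Forstneri\v c \cite[Theorem 1.2]{F}. It implies that the graph of a continuous map $\Omega\to X$ which is holomorphic in the interior has a neighborhood in $\C\times X$ that is fiberwise biholomorphic to an open set in a holomorphic vector bundle over a neighborhood of $\Omega$. Such a bundle is trivial. Thus $u(w)=\Psi(w,\xi_0(w))$ on $\Omega$, where $\Psi$ is holomorphic near the graph of $\xi_0$ in $\C\times\C^n$ and $\Psi_\xi=\partial\Psi/\partial\xi$ is invertible. By Lemma \ref{maximizer} and Parseval's identity, $\xi_0\in\cH^n$.

Near $|w|=4$, let $\Theta(w)$ be the matrix of $\Psi_\xi(w,\xi_0(w))$ in the chart $z_p$. Holomorphic vector bundles on a disc are trivial. So there are invertible holomorphic matrices, $P$ near $\Omega$ and $Q$ near $\{|w|\geq4\}\cup\{\infty\}$, with $\Theta P=Q$. On $|w|=1$, write the Gram matrix of the frame $\Psi_\xi P$ with respect to $\omega$ as $Y^*Y$, with $Y^{\pm1}$ exterior and of class $H^1$. Put $E=\Psi_\xi PY^{-1}$ on $\Omega$, and $E=QY^{-1}$ in the chart for $|w|\geq4$. This proves (1).

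Consider the holomorphic map
$$T(\xi,\mu)=\big(z_p\circ\Psi(w,\xi(w))\big)_+-h(\mu w),\qquad|w|=4,$$
from a neighborhood of $(\xi_0,r)$ in $\cH^n\times\C$ to the $H^1$ functions with only positive modes. It vanishes at $(\xi_0,r)$. Its derivative in $\xi$ is $v\mapsto(\Theta v)_+$, which has the right inverse $e\mapsto P(Q^{-1}e)_+$. So $T^{-1}(0)$ is a complex submanifold near $(\xi_0,r)$. Its tangent vectors are the pairs $(v,cr)$ with $(\Theta v)_+=ce_0$, where $e_0=rw\,h'(rw)$.

Let $b_0=(Q^{-1}e_0)_+$, which is holomorphic on $|w|\leq4$, and let $b=(Yb_0)_+$. If $b$ were zero, then $b_0$, $e_0$ and $h$ would vanish. The loop $f|_{|\zeta|=1/2}$ would then bound the holomorphic disc $a+k$ with the opposite orientation, so $A_\omega(1/2)\leq0$. This contradicts admissibility.

If $U_+=cb$, then $(Y^{-1}U)_+=cb_0$. Hence $v=PY^{-1}U$ lies in $\cH^n$ and $(\Theta v)_+=ce_0$. Choose a holomorphic curve $(\xi_\tau,\mu_\tau)$ in $T^{-1}(0)$ through $(\xi_0,r)$ with velocity $(v,cr)$, and put $u_\tau=\Psi(\cdot,\xi_\tau)$. The positive part of $z_p\circ u_\tau$ is $h(\mu_\tau w)$, so the Laurent series extends $u_\tau$ to $|w|<1/|\mu_\tau|$. Define $f_\tau(\zeta)=u_\tau(\zeta/\mu_\tau)$. Its positive part is $h$. The remaining constraints hold strictly at $\tau=0$ by Lemma \ref{maximizer}, so they persist for small $\tau$.
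\end{proof}

Let $t=\log|w|^2$, and let $\av{\cdot}_t$ be the mean over the corresponding circle. In the coordinates $\xi$ above, $u_\tau$ and $E$ have entries in $\cH$. So the means that appear below are smooth in $\tau$, and those involving no derivative in $w$ are $C^1$ in $t$ up to $t=0$.

For a family as in Lemma \ref{variations}, put $V=\partial_\tau u_\tau$ and $W=\partial_\tau f_\tau$ at $\tau=0$. In the chart $z_p$, the field $W$ is exterior because $h$ is fixed, and
\begin{equation}\label{VW}
V(\zeta/r)=W(\zeta)+c\,\zeta f'(\zeta).
\end{equation}
Regard a closed real $(1,1)$-form $\alpha$ as a Hermitian form, and regard $A_\alpha$ as a function of $\tau$ and $t$. At $\tau=0$,
\begin{equation}\label{var}
\partial_tA_\alpha=\av{\alpha(wu',wu')}_t,\qquad\partial_\tau A_\alpha=\av{\alpha(V,wu')}_t,\qquad\partial_\tau\partial_{\bar\tau}A_\alpha=\partial_t\av{\alpha(V,V)}_t .
\end{equation}
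The first identity follows from the definition of $A_\alpha$. The other two follow from \eqref{stokes} for $|w|\geq4$. They extend to all $t\geq0$ because their $t$-derivatives are consequences of the local identities
$$\partial_\tau\alpha(u_\tau',u_\tau')=\partial_w\alpha(V,u'),\qquad\partial_\tau\partial_{\bar\tau}\alpha(u_\tau',u_\tau')=\partial_w\partial_{\bar w}\alpha(V,V).$$

Let $L_0$ be the circle mean of $\log|\det E|^2$ in the chart $z_p$ for $|w|\geq4$. It does not depend on the radius, by Lemma \ref{variations}. Let $|\det E|_\theta^2$ be the determinant of the Gram matrix of $E$ for $\theta$. Since $\ddbar\log|\det E|^2_\theta=-u^*\Ric(\theta)$, we obtain
\begin{equation}\label{detE}
\partial_t\av{\log|\det E|^2_\theta}_t=-A_{\Ric(\theta)},\qquad\av{\log|\det E|^2_\theta}_0=-M_r(F\circ f).
\end{equation}

\begin{lemma}\label{second}
We have $L_0-\log r^2\leq-\frac14\log r+C_\epsilon$.
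\end{lemma}

\begin{proof}
Let $b^{(j)}$ be the partial sums of the Fourier series of $b$, and let $c=1/\sigma(b^{(j)})$. These numbers converge to $1/\sigma(b)$. Apply Lemma \ref{nehari} to $b^{(j)}$, add $c(b-b^{(j)})$ to the first column, and call the resulting matrix $U$. Then $U_+=(cb,0,\dots,0)$, and the added term tends to zero in $H^1$. So, as $j\to\infty$, on the unit circle
\begin{equation}\label{U}
UU^*=I+o(1)\ \text{ uniformly},\qquad\operatorname{Re}\av{\tr(U^*wU')}_0\geq1-o(1),
\end{equation}
and $\det U$ has winding number at least one. Lemma \ref{variations} gives $n$ families, with fields $V_l=EU_l$ and $W_l$. The parameter $\mu_\tau$ has velocity $cr$ in the first family and velocity zero in the others. We write $\mathcal L$ for the sum over these families of $\partial_\tau\partial_{\bar\tau}$ at $\tau=0$. By maximality, $\mathcal L\cF\leq0$.

Write $A=A_\omega(r)$ and $J=\av{|wu'|_\omega^2}_0$. Let $H$ be the Gram matrix of $E$ for $\omega$, so that $H=I$ at $t=0$. Since $\log\det H=F\circ u+\log|\det E|_\theta^2$, formula \eqref{detE} gives, at $t=0$,
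$$N:=\av{\tr\partial_tH}_0=\partial_t\av{F\circ u}_t-A_{\Ric(\theta)} .$$

We first use the restrictions $(f,re^{t/2})$ as competitors. The right derivative of $\cF$ in $t$ is nonpositive at $t=0$. The last two terms of \eqref{functional} increase with $t$, and $\partial_t\av{\varphi\circ u}_t=A_\omega-A_\theta$. Hence
\begin{equation}\label{radial}
\frac JA\leq1+N+KA .
\end{equation}
Next, \eqref{var} and \eqref{U} give
$$\mathcal LA=\partial_t\av{\tr(U^*HU)}_t\big|_{t=0}\geq1+N-o(1),$$
while the sum of the $n$ quantities $|\partial_\tau A|^2$ is at most
$$\sum_l\av{|\omega(V_l,wu')|^2}_0=J+o(1).$$
Combining these with \eqref{radial}, we find
\begin{equation}\label{logA}
\mathcal L\log A\geq\frac{1+N}{A}-\frac J{A^2}-o(1)\geq-K-o(1).
\end{equation}

To differentiate the integral in \eqref{functional}, split it at $|w|=4$. Use \eqref{var} on the inner part and a potential for $\beta$ on the outer part. The result is
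$$\mathcal L\int_r^{1/2}A_\beta\,d\log s^2=\sum_lM_{1/2}\,\beta(W_l,W_l)-\sum_l\av{\beta(V_l,V_l)}_0 .$$
We have $\ddbar G+\beta=K\omega-\Ric(\omega)$. So the last sum and the term $-M_r(G\circ f)$ together contribute
$$-\sum_l\av{(K\omega-\Ric(\omega))(V_l,V_l)}_0=\av{S(\omega)\circ u}_0-nK+o(1)\geq-1-nK-o(1).$$
The velocity of $a$ is the mean of $W_l$. By the choice of $K$, the first sum and the term $-\chi(a)$ together contribute at least $\sum_lM_{1/2}|W_l|^2$. Finally $\mathcal L\log|\mu_\tau|^2=0$ and $\mathcal L|\mu_\tau|^{1/4}=r^{1/4}c^2/64$. Adding these contributions to \eqref{logA}, we conclude that for large $j$
\begin{equation}\label{gain}
\sum_lM_{1/2}|W_l|^2+\frac{\epsilon}{64}\,r^{1/4}c^2\leq(n+1)K+2 .
\end{equation}

The fields $W_l$ are exterior, so \eqref{gain} bounds them pointwise on $|\zeta|=3/4$. By \eqref{VW}, on the circle $|w|=3/(4r)$ we have
$$|\det(V_1,\dots,V_n)|^2\leq C(1+c^2)\leq C_\epsilon r^{-1/4}.$$
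On the other hand, $\av{\log|\det U|^2}_t$ is a convex function of $t$. It is $o(1)$ at $t=0$, and its initial slope is the winding number of $\det U$. So it is at least $t-o(1)$. Since $\det(V_1,\dots,V_n)=\det E\det U$, the lemma follows by taking $e^t=9/(16r^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main2}]
Integrating \eqref{detE} gives
$$-M_r(F\circ f)-\int_r^{1/2}A_{\Ric(\theta)}\,d\log s^2=L_0+O(\eta).$$
Insert this into \eqref{functional}. By Lemma \ref{second} and Lemma \ref{apriori}, parts (2) and (4),
$$\cF(f,r)\leq\log A_\omega(r)+L_0-\log r^2+C_\epsilon\leq\tfrac14\log r+C_\epsilon .$$
The constant does not depend on $r_0$, $\eta$ or $\kappa$. Choose $r_0$ so that the right-hand side is negative for $r<r_0$. This contradicts $\cF(f,r)>C_0\epsilon$.

Hence $\cF\leq C_0\epsilon$ for all admissible annuli and all $\kappa\in(0,1)$, and so also for $\kappa=0$. Given $p\in X$ and a Euclidean unit vector $v$, apply this to the annulus $z_p\circ f=\rho\zeta v$, for which $A_\beta\geq0$. Letting $r\to0$ gives
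$$\log|v|^2_{\omega(p)}-F(p)-K\varphi(p)\leq C_0\epsilon .$$
Thus $\omega\leq(1+C\epsilon)e^F\theta$. Finally, $e^F$ is the product of the eigenvalues of $\omega$ with respect to $\theta$, so the two inequalities in the proposition are equivalent.
\end{proof}

\section{Proof of Theorem \ref{main3}}

\begin{lemma}\label{reference}
For every $\eta>0$ there exists $\lambda=\lambda(n,\eta)>0$ such that, if \eqref{flow} holds and $s\in[0,1]$, then
$$\omega(s)=\theta+\ddbar\varphi,$$
where $\theta$ is $\eta$-flat, $|\theta-\omega(1)|_\theta\leq\eta$, and $|\varphi|+|d\varphi|_\theta\leq\eta$.
\end{lemma}

\begin{proof}
Let $F_t=\log(\omega(t)^n/\omega(1)^n)$. Then $\Ric(\omega(t))=\Ric(\omega(1))-\ddbar F_t$. Integrating the flow equation gives the required identity, with
$$\theta=\omega(1)+(1-s)\Ric(\omega(1)),\qquad\varphi=-\int_s^1F_t\,dt .$$
By \eqref{flow} and Shi's estimates \cite{Sh},
\begin{equation}\label{shi}
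|\nabla^kRm(\omega(t))|\leq C_k\lambda t^{-1-k/2},\qquad t^{C\lambda}\omega(1)\leq\omega(t)\leq t^{-C\lambda}\omega(1).
\end{equation}
Since $\partial_tF_t=-S(\omega(t))$ and $F_1=0$, it follows that
$$|F_t|\leq C\lambda\log(1/t),\qquad|dF_t|_{\omega(1)}\leq C\lambda t^{-1/2-C\lambda}.$$
Both bounds are integrable in $t$, so $|\varphi|+|d\varphi|_{\omega(1)}\leq C\lambda$.

As $\lambda\to0$, the pointed K\"ahler manifolds $(X,\omega(1),p)$ converge smoothly to $\C^n$, by \eqref{shi} and the bound on the injectivity radius. The linear coordinates become almost holomorphic. They can be corrected to holomorphic coordinates by solving a $\bar\partial$-equation on a large ball. So for small $\lambda$, every point is the center of a holomorphic chart onto $\B_5$ in which $\omega(1)$ is as close to $\euc$ in $C^4$ as we wish. Hence $\theta$ is $\eta$-flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
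The conditions \eqref{flow} are preserved by the parabolic rescaling that takes time $t\leq1$ to time $1$. So we may assume that $t=1$. By continuity we may also assume that $s>0$. The maximum principle gives $S(\omega(s))\geq-1$. By \eqref{shi}, the form $\omega(s)$ is uniformly equivalent to $\theta$ and $\varphi$ has bounded derivatives, with constants depending on $s$. The theorem now follows from Lemma \ref{reference} and Proposition \ref{main2}, applied with $\epsilon/2$.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main4}}

We use the following form of Perelman's pseudolocality theorem \cite[Section 3]{LNN}; see also \cite{P,W}. For every $\lambda>0$ there is $\delta>0$, depending also on the dimension, with this property. If $g$ is complete with bounded curvature and $\nu(g,2)\geq-\delta$, then the bounded curvature Ricci flow from $g$ exists for unit time and satisfies $|Rm|\leq\lambda/t$. This flow preserves the K\"ahler condition \cite{Sh}. After multiplying time by $4$, it solves $\partial_t\omega=-\Ric(\omega)$.

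\begin{lemma}\label{pseudo}
For every $\lambda>0$ there exists $\delta>0$ such that, under the hypotheses of Theorem \ref{main1}, the K\"ahler--Ricci flow from $\omega$ satisfies \eqref{flow}.
\end{lemma}

\begin{proof}
Only the bound on the injectivity radius remains to be checked. Suppose that it fails at $(x_j,t_j)$ for a sequence with $\delta_j\to0$. The metrics $t_j^{-1}g_j(t_j)$ have curvature tending to zero, with all derivatives. By the monotonicity of the entropy they satisfy $\nu(\cdot,1)\geq-\delta_j$, so they are uniformly noncollapsed \cite{P}. A subsequence based at $x_j$ converges smoothly to a complete flat manifold with $\nu(\cdot,1)\geq0$. Such a manifold is Euclidean space \cite{LNN}, and this is a contradiction.
\end{proof}

In the rest of this section $o(1)$ denotes quantities that tend to zero with $\delta$, uniformly in $X$. Let $d_t$ be the distance function of $\omega(t)$, so that $d=d_0$.

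\begin{lemma}\label{dist}
We have $(1-o(1))\,d_1\leq d\leq d_1+o(1)$. If $d_1(y,y')\leq1$, then also
$$d(y,y')\leq(1+o(1))\,d_1(y,y')^{1-o(1)}.$$
\end{lemma}

\begin{proof}
Since $n=2$, Theorem \ref{main3} and Lemma \ref{pseudo} give
\begin{equation}\label{schwarz}
\omega\geq(1-o(1))\,\omega(1).
\end{equation}
This proves the lower bound. By \cite[Lemma 8.3]{P}, the bound $|Rm|\leq\lambda/t$ implies $\partial_td_t\geq-C\sqrt{\lambda/t}$. Hence $d\leq d_t+C\sqrt{\lambda t}$. The choice $t=1$ gives the first upper bound. For the second, take $t=d_1(y,y')^2$ and use $d_t\leq t^{-C\lambda}d_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For $r\leq1$ the metric $r^{-2}g$ also satisfies \eqref{hyp}, so we may assume that $r=1$. Apply Lemma \ref{reference} with $s=0$, and use the chart $z=z_x$ to identify a neighborhood of $x$ with $\B_5$. As in \eqref{pot},
\begin{equation}\label{pot2}
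\omega=\euc+\ddbar\psi\quad\text{on }\B_4,\qquad\|\psi\|_{C^1}=o(1).
\end{equation}

(1) On $\B_2$ we have $d_1(y,y')=(1+o(1))|z(y)-z(y')|$. Lemma \ref{dist} gives $d(y,y')=|z(y)-z(y')|+o(1)$ there, and
\begin{equation}\label{balls}
\B_{1-o(1)}\subset B(x,1)\subset\B_{1+o(1)},\qquad\B_4\subset B(x,5).
\end{equation}
This proves the Gromov--Hausdorff estimate. The remaining assertions follow from \eqref{schwarz} and Lemma \ref{dist}.

(2) Integration by parts in \eqref{pot2} gives $\int_{\B_3}\omega\wedge\euc\leq C$. So for every fixed $\phi\in C_c^\infty(\B_3)$,
$$\int\phi\,(\omega^2-\euc^2)=\int\psi\,\ddbar\phi\wedge(\omega+\euc)=o(1).$$
Take for $\phi$ cutoff functions that approximate the indicator function of $\B_1$ from above and from below, and use \eqref{balls}.

(3) Let $\Phi=|z|^2+\psi$, so that $i\partial\Phi\wedge\bar\partial\Phi\leq C\euc$. Let $\alpha$ be a closed positive $(1,1)$-form and $\phi$ a fixed cutoff function. Integration by parts and the Cauchy--Schwarz inequality give
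$$\int\phi^2v^2\,\omega\wedge\alpha=-\int i\partial(\phi^2v^2)\wedge\bar\partial\Phi\wedge\alpha\leq C\int_{\operatorname{supp}\phi}(i\partial v\wedge\bar\partial v+v^2\euc)\wedge\alpha .$$
Apply this with $\alpha=\omega$ and a cutoff between $\B_2$ and $\B_3$. Then apply it with $\alpha=\euc$ and a cutoff between $\B_3$ and $\B_4$. We obtain
$$\int_{\B_2}v^2\omega^2\leq C\int_{\B_4}i\partial v\wedge\bar\partial v\wedge(\omega+\euc)+C\int_{\B_4}v^2\euc^2 .$$
Subtract from $v$ its Euclidean mean over $\B_4$. By the Euclidean Poincar\'e inequality, the last term is then at most $C\int_{\B_4}i\partial v\wedge\bar\partial v\wedge\euc$. By \eqref{schwarz} we have $\euc\leq2\omega$. Hence the right-hand side is at most $C\int_{\B_4}|\nabla v|^2dV$, and \eqref{balls} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
By Lemma \ref{pseudo} and \eqref{shi}, a subsequence of $(X_j,\omega_j(1),x_j)$ converges smoothly to a complete K\"ahler surface $(Z,\omega_Z,x)$. Pull back the distance functions of $g_j$ to compact subsets of $Z$. By Lemma \ref{dist} they are equicontinuous. A subsequence converges locally uniformly to a metric $d$ satisfying the inequalities of that lemma with respect to the distance of $\omega_Z$. The lower bound in Lemma \ref{dist} shows that balls for $g_j$ are contained in balls for $g_j(1)$ of comparable radius. So the convergence holds in the pointed Gromov--Hausdorff sense.

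After passing to a further subsequence, a covering family of the holomorphic charts converges to holomorphic charts on $Z$. The potentials in \eqref{pot2} converge uniformly to Lipschitz functions. Hence $\omega_j$ converges weakly to a closed positive current $\omega_\infty$, which dominates $\omega_Z/2$ by \eqref{schwarz}. The volume forms $\omega_j^2/8$ converge weakly to $\omega_\infty^2/8$, by the continuity of the Monge--Amp\`ere operator under uniform convergence \cite{BT}. The estimates in the proof of Theorem \ref{main1}, parts (1) and (2), pass to the limit. The volume bounds imply that the Hausdorff dimension is four.
\end{proof}

\section{Proof of Theorem \ref{main5}}

We shorten a real line by a small fixed factor at each of many widely separated scales. This is a K\"ahler counterpart of the constructions in \cite{LNN}. We may assume that $\delta<1/100$.

Write $z_1=x_1+iy_1$ and $\mathbf y=(y_1,z_2,\dots,z_n)\in\mathbb R^m$, where $m=2n-1\geq5$. In the sense of distributions, $\Delta^2|\mathbf y|^{-1/2}$ is a positive multiple of $|\mathbf y|^{-9/2}$. Let $v$ be the convolution of $-|\mathbf y|^{-1/2}$ with a standard mollifier. Then
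\begin{equation}\label{v}
-\Delta^2v\geq c(1+|\mathbf y|)^{-9/2},\qquad|\nabla^kv|\leq C_k(1+|\mathbf y|)^{-1/2-k}.
\end{equation}
Moreover $\partial_{y_1}^2v(\mathbf y_0)<0$ at some point $\mathbf y_0$ far out on the $y_1$-axis.

Let $\mathcal K$ be the set of K\"ahler forms $\euc+\ddbar\psi$, where $\psi$ is a smooth function of $\mathbf y$ with compact support in $\{|\mathbf y|<\delta\}$. These metrics are complete and have bounded curvature. We say that a metric satisfies $LS(a)$ on an open set if
$$\int u^2\log u^2\,dV\leq4t\int|\nabla u|^2dV-n\log(4\pi t)-2n+a$$
for all $t>0$ and all $u$ with compact support in that set and $\int u^2dV=1$. The Euclidean metric satisfies $LS(0)$.

\begin{lemma}\label{step}
There are constants $\tau_0,c_1,C_1>0$, depending only on $n$, with the following property. Let $0<\tau<\tau_0$, let $\omega\in\mathcal K$ satisfy $LS(a)$ on $\C^n$ with $a\geq C_1\tau$, and let $x\in\{|\mathbf y|<\delta\}$. Then there are $\omega_\ell\in\mathcal K$ and points $x_\ell\to x$ such that, as $\ell\to0$:
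\begin{enumerate}
\item $\inf S(\omega_\ell)\geq\inf S(\omega)-o(1)$;
\item $\omega_\ell$ satisfies $LS(a+o(1))$ on $\C^n$;
\item $|\partial_{x_1}|^2_{\omega_\ell}(x_\ell)\leq(1-c_1\tau)\,|\partial_{x_1}|^2_\omega(x)$;
\item the $\omega_\ell$-distance from $x_\ell$ to $\{|\mathbf y|\geq\delta\}$ exceeds the $\omega$-distance from $x$ to this set by at most $o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For this proof we change to complex affine coordinates centered at $x$, in which $\omega(x)=\euc$ and the new $\partial_{x_1}$ is a positive multiple of the old one. Choose $\rho>0$ small, depending on $\omega$, $x$ and $\tau$, so that in particular $|\omega-\euc|\leq\tau$ for $|\mathbf y|\leq2\rho$. Let $\phi(\mathbf y)$ be a cutoff function supported there and equal to one for $|\mathbf y|\leq\rho$. Define
$$\omega_\ell=\omega+\gamma,\qquad\gamma=\tau\ell^2\,\ddbar\big(\phi(\mathbf y)\,v(\mathbf y/\ell)\big),$$
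and let $x_\ell$ be the point with $x_1=0$ and $\mathbf y=\ell\mathbf y_0$. Assertion (3) follows from the choice of $\mathbf y_0$. The forms $\gamma$ are bounded by $C\tau$ and tend to zero smoothly away from the line $\mathbf y=0$. Applying this along a fixed path that meets the line only at $x$ gives (4).

For (1) it suffices to consider $|\mathbf y|\leq\rho$. There
$$S(\omega_\ell)-S(\omega)\geq-\tfrac14\Delta\tr_{\euc}\gamma-C\big(\tau|\nabla^2\gamma|+|\nabla\gamma|^2\big)-C_\omega\big(|\nabla\gamma|+|\gamma|\big).$$
By \eqref{v}, for $\ell<\rho$ the right-hand side is at least
$$\tau\,(c-C\tau-C_\omega\rho)\,\ell^{-2}(1+|\mathbf y|/\ell)^{-9/2}.$$
This is nonnegative when $\tau_0$ and $\rho$ are small.

For (2) we use Hardy's inequality $\int u^2|\mathbf y|^{-2}\leq C\int|\nabla u|^2$. It holds for the Euclidean metric, and with a constant $C_\omega$ for $\omega$ and $\omega_\ell$. Note also that multiplying the gradient term in $LS(a)$ by $1+s$ amounts to replacing $a$ by $a+n\log(1+s)$.

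On $\{|\mathbf y|<\rho\}$, the metric $\omega_\ell$ is within a factor $1+C\tau$ of $\euc$. The density $\vartheta=\omega_\ell^n/\euc^n$ satisfies $|\nabla\log\vartheta|\leq C\tau/|\mathbf y|$ there. Apply the Euclidean inequality to $u\sqrt\vartheta$ and use Hardy's inequality. This shows that $\omega_\ell$ satisfies $LS(C_1\tau)$ on $\{|\mathbf y|<\rho\}$. On $\{|\mathbf y|>\sqrt\ell\}$ we have $|\gamma|+|\mathbf y||\nabla\gamma|=o(1)$. The same argument, comparing with $\omega$, shows that $\omega_\ell$ satisfies $LS(a+o(1))$ on this set.

Using logarithmic cutoffs, choose $\phi_1,\phi_2$ supported in these two sets, with $\phi_1^2+\phi_2^2=1$ and $|\nabla\phi_i|\leq o(1)/|\mathbf y|$. In what follows, integrals are taken with respect to $\omega_\ell$. Let $\int u^2=1$ and $m_i=\int\phi_i^2u^2$. By Hardy's inequality,
$$\sum_i\int|\nabla(\phi_iu)|^2=\int|\nabla u|^2+\sum_i\int u^2|\nabla\phi_i|^2\leq(1+o(1))\int|\nabla u|^2 .$$
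By Jensen's inequality, $\int u^2\phi_i^2\log\phi_i^2\geq m_i\log m_i$. Therefore
$$\int u^2\log u^2\leq\sum_i\int\phi_i^2u^2\log\frac{\phi_i^2u^2}{m_i}.$$
Applying the two local inequalities to $\phi_iu/\sqrt{m_i}$ proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main5}]
Fix $\tau<\tau_0$ with $C_1\tau<\delta/4$. Start from the Euclidean metric and the origin, and apply Lemma \ref{step} $N$ times, each time with $\ell$ sufficiently small. We obtain a metric $g$ in $\mathcal K$ which satisfies $R\geq-\delta/4$ and $LS(\delta/2)$. Hence $\nu(g,2)\geq-\delta$. We also obtain a point $x$, within distance $2\delta$ of the Euclidean region $\{|\mathbf y|\geq\delta\}$, at which $|\partial_{x_1}|_g^2\leq(1-c_1\tau)^N$.

The ball $B(x,1/2)$ contains a Euclidean ball of radius $1/8$ lying in the Euclidean region. Translations in $x_1$ are isometries of $g$. So $B(x,1)$ contains all translates of this Euclidean ball by amounts up to $\frac12(1-c_1\tau)^{-N/2}$. Its volume exceeds $\delta^{-1}$ when $N$ is large.
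\end{proof}

\end{document}
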